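\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{a4wide}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bs}{\backslash}
\newcommand{\Gd}{\widehat G}
\newcommand{\gd}{\widehat{\mathfrak g}}
\newcommand{\whit}{\mathcal{W}}
\newcommand{\cent}{\mathcal{S}}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\stint}{\int^{st}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\res}{res}
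\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Integrality and congruences for Whittaker coefficients]{Integrality and congruences for Whittaker--Fourier coefficients of cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Lapid--Mao conjecture for an arbitrary split semisimple group over a function field, with arbitrary ramification. We prove that the ratio of its two sides is $\ell$-integral, and that congruent Langlands parameters have congruent ratios. For $G_2$, $F_4$ and $E_8$ we deduce a congruence form of the conjecture for the parameters which are congruent to a Kloosterman sheaf.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
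\tableofcontents

\section{Introduction}

Let $F$ be the function field of a smooth, projective, geometrically connected curve $X$ over $\F_q$, of characteristic $p$, and let $\A$ be its adele ring. Let $G$ be a split semisimple group, $N$ a maximal unipotent subgroup and $\psi_N$ a non-degenerate character of $N(F)\bs N(\A)$. Put
\[
\whit(\varphi)=\int_{N(F)\bs N(\A)}\varphi(n)\psi_N(n)^{-1}\ dn,
\]
with total measure $1$, and define $\whit^\vee$ in the same way using $\psi_N^{-1}$. Lapid and Mao \cite{LM} attach to a generic cuspidal representation $\pi$ the constant $c_\pi$ for which
\begin{equation}\label{eq: LM}
\whit(\varphi)\whit^\vee(\varphi^\vee)=
\frac{\Delta_G^S(1)}{c_\pi\vol(G(F)\bs G(\A))\,L^S(1,\pi,\Ad)}
\stint_{N(F_S)}(\pi(n)\varphi,\varphi^\vee)\psi_N(n)^{-1}\ dn .
\end{equation}
Here $S$ is a large finite set of places, $\Delta_G^S(1)$ is a product of zeta values and $\stint$ is a stable integral. Their conjecture is that
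\[
c_\pi=|\cent_\sigma|,\qquad \cent_\sigma=C_\sigma/Z(\Gd),
\]
where $\sigma$ is the parameter of $\pi$ and $C_\sigma$ is its centralizer in the dual group $\Gd$. They work over number fields, where $\sigma$ is hypothetical. Over function fields it is provided by V.~Lafforgue \cite{VL}.

Over number fields the formula is known for $\GL_n$ and $\SL_n$ \cite{LM}, for unitary groups \cite{BPC,Mo} and for $\operatorname{GSp}_4$ \cite{FM}. Under archimedean hypotheses it is known for metaplectic groups \cite{LM2}, for symplectic and even orthogonal groups \cite{LMM}, and for $G_2$ \cite{G2}. These proofs all go through Rankin--Selberg integrals or theta lifts which are special to the group. Over function fields, everywhere unramified forms can be approached through the geometric Langlands correspondence (see \cite{BZSV,GR,OAI}). For ramified forms on a group such as $E_8$ we know of no earlier result which ties $\whit(\varphi)$ to the adjoint $L$-value.

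The purpose of this paper is to prove such a result for all $G$ and all levels. Fix a prime $\ell\ne p$ and an isomorphism $\overline\Q_\ell\simeq\C$. Let $E$ be a sufficiently large finite extension of $\Q_\ell$, with ring of integers $\OO$ and uniformizer $\lambda$. Let $S$ be a non-empty finite set of places which contains the places where $\psi_N$ is ramified and those whose residue field has at most $5$ elements. A continuous homomorphism
\[
\sigma:\pi_1(X-S)\rightarrow\Gd(\OO)
\]
is \emph{elliptic} if its image lies in no proper parabolic subgroup of $\Gd$ over $\overline\Q_\ell$. Let $\HH_\sigma$ be the space of cusp forms with parameter $\sigma$. For $m\ge0$ put
\[
\kappa_m(\sigma)=\sum_\pi\frac{|\cent_\sigma|}{c_\pi}.
\]
The sum is finite. It runs over the classes of generic constituents $\pi$ of $\HH_\sigma$ which are unramified outside $S$ and have depth $\le m$ at $S$. (Multiplicities are discussed in \S\ref{sec: cpi}.) In the setup of \cite{LM} exactly one $\pi$ contributes once $m$ is large, and the conjecture says that $\kappa_m(\sigma)=1$.

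\begin{theorem}\label{thm: main}
Assume that $\ell$ does not divide the order of the group scheme $Z(G)$. Let $\sigma,\sigma'$ be elliptic and $m\ge0$. Then
\begin{enumerate}
\item $\kappa_m(\sigma)\in\overline\Z_\ell$.
\item If $\sigma\equiv\sigma'\pmod{\lambda^k}$ then $\kappa_m(\sigma)\equiv\kappa_m(\sigma')\pmod{\lambda^k}$.
\end{enumerate}
\end{theorem}

There is no condition on $p$, on the ramification, or on the reduction of $\sigma$, which may even be trivial. If $G$ is adjoint then every $\ell\ne p$ is allowed, including the primes which divide $|\cent_\sigma|$. The first part says that $|C_\sigma|L^S(1,\sigma,\Ad)$ accounts for the whole denominator of the Whittaker period, as the conjecture predicts. Varying $\ell$ gives the following.

\begin{corollary}\label{cor: algebraic}
If $\sigma$ has Zariski dense image then $\sum_\pi c_\pi^{-1}$ is an algebraic number, integral away from $p|Z(G)|$.
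\end{corollary}

The second part carries the conjecture, as a congruence, from one parameter to every parameter with the same reduction. Since $\sigma$ is not assumed to be automorphic, this contains an automorphy lifting theorem. Unlike that of \cite{BHKT}, it needs no hypothesis on the residual image. It needs one Whittaker coefficient instead.

\begin{corollary}\label{cor: lifting}
Let $\ell,\sigma,\sigma'$ be as in Theorem \ref{thm: main}, and suppose that the reductions of $\sigma$ and $\sigma'$ have conjugate semisimplifications. If $\kappa_m(\sigma')$ is an $\ell$-adic unit for some $m$, then $\sigma$ is the parameter of a globally generic cuspidal representation.
\end{corollary}

One parameter for which we can check the conjecture is the Kloosterman sheaf $\sigma_0$ of Heinloth--Ng\^o--Yun \cite{HNY}. This leads to an unconditional statement.

\begin{theorem}\label{thm: Kl}
Let $G$ be of type $G_2$, $F_4$ or $E_8$, and let $F=\F_q(t)$ with $p>3$ and $q>5$. Assume that $\ell\nmid|G(\F_q)|$. Let $\sigma$ be elliptic and congruent to $\sigma_0$ modulo $\lambda^k$, $k\ge1$. Then $\sigma$ is the parameter of a globally generic cuspidal representation, and
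\[
\sum_\pi\frac{|\cent_\sigma|}{c_\pi}\equiv1\pmod{\lambda^k}.
\]
Here $\pi$ runs over the generic constituents of $\HH_\sigma$ which have the same simple supercuspidal component at $\infty$ as the Kloosterman form, are Iwahori-spherical at $0$, have depth zero at the other places of $S$, and are unramified outside $S$.
\end{theorem}

These results fall short of the conjecture. We do not prove that $\kappa_m(\sigma)=1$, or even that it is a unit, for general $\sigma$. We also say nothing at the prime $p$.

The idea of the proof is as follows. The number $L^S(1,\sigma,\Ad)$ is the Jacobian of the equations which isolate $\sigma$ among all parameters. Grothendieck duality then produces an excursion operator equal to $|C_\sigma|L^S(1,\sigma,\Ad)$ times the projector onto $\HH_\sigma$. This is the familiar link between adjoint $L$-values and congruences, which goes back to Hida \cite{Hi} and rests on Tate's determinant formula \cite[Appendix]{MR}. (Elliptic parameters were isolated rationally in \cite{LZ}.) If $\sigma$ is reducible modulo $\lambda$, the construction has a pole along $\lambda=0$. To remove it we put $\sigma$ in a family over $\OO[T]$ which is irreducible away from $\lambda=T=0$. The family does not come from the Galois group of $F$. However, by a theorem of Shafarevich each of its finite truncations does, at the cost of auxiliary ramification, as in the Taylor--Wiles method. The auxiliary places are harmless because $c_\pi$ is independent of $S$. A residue theorem in the two variables $\lambda,T$ then gives both parts of Theorem \ref{thm: main}.

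The paper is arranged as follows. In \S\ref{sec: local} we prove an integral version of the local theory of \cite{LM}. In \S\ref{sec: global} we restate Theorem \ref{thm: main} in terms of Poincar\'e series and derive the two corollaries. The residue calculus, which involves no automorphic forms, is in \S\ref{sec: residues}. It is applied in \S\ref{sec: proof}. Theorem \ref{thm: Kl} is proved in \S\ref{sec: example}.

\section{Integral Fourier coefficients of matrix coefficients}\label{sec: local}

In this section $G$ and $N$ denote groups of points over a completion $F_v$. We assume that $\OO$ contains $\sqrt q$ and the $p$-th roots of unity. Haar measures are such that open pro-$p$ subgroups have volume in $p^{\Z}$. Let $\Hk_\OO$ be the algebra of locally constant, compactly supported, $\OO$-valued measures on $G$, and let $\xi\mapsto\xi^\vee$ be induced by inversion. We write $e_K$ and $e_{K,\chi}$ for the idempotents attached to a compact subgroup $K$ and a character $\chi$.

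\subsection{}
For a representation $\pi$ of finite length put
\[
(u,u^\vee)^{\psi_N}=\stint_N(\pi(n)u,u^\vee)\psi_N(n)^{-1}\ dn .
\]
This means the common value, if there is one, of the integrals over all large compact open subgroups of $N$. It is a pairing between the twisted Jacquet modules $\pi_{\psi_N}$ and $(\pi^\vee)_{\psi_N^{-1}}$.

We use two facts from \cite[Proposition 2.3, Lemma 2.6, Proposition 2.8]{LM}. Let $\pi=\Ind_P^G\tau$ with $\tau$ irreducible and cuspidal. First, the stable integral exists for $\pi$, and hence for its subquotients. Second, the Jacquet integrals identify the twisted Jacquet modules of $\pi,\pi^\vee$ with those of $\tau,\tau^\vee$, compatibly with the pairings.

The proofs of these facts involve only finite sums over pro-$p$ groups and the compact support, modulo the center, of the matrix coefficients of $\tau$. They therefore apply to $F_v$ of characteristic $p$, and to coefficients in $\overline\F_\ell$. For the basic theory over $\overline\F_\ell$ we refer to \cite[Ch.~II]{Vi}.

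\begin{proposition}\label{prop: perfect}
Let $\pi$ be a finite direct sum of absolutely irreducible representations over $E$. Let $L\subset\pi$ be an admissible $G$-stable lattice and $L^\vee\subset\pi^\vee$ the dual lattice. Then $L_{\psi_N}$ and $(L^\vee)_{\psi_N^{-1}}$ are free of finite rank over $\OO$, and $(\cdot,\cdot)^{\psi_N}$ is a perfect pairing between them.
\end{proposition}

\begin{proof}
We first show that the pairing is non-degenerate for every irreducible representation $\rho$ over $\overline\F_\ell$ or $\overline\Q_\ell$.

Let $\tau$ be an irreducible cuspidal representation of a Levi subgroup and fix $u^\vee\ne0$. Then $u\mapsto(\tau(\cdot)u,u^\vee)$ embeds $\tau$ in a space of functions which are compactly supported modulo the center. The twisted Jacquet functor is exact. Hence, if $u$ has non-zero image in the twisted Jacquet module, the twisted integral of $n\mapsto(\tau(gn)u,u^\vee)$ is non-zero for some $g$. Thus the pairing for $\tau$ has no left kernel, and the same holds for $\Ind_P^G\tau$.

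Embed $\rho$ in such an induced representation. Its twisted Jacquet module injects, and the pairing of $\rho$ with $\Ind_P^G\tau^\vee$ factors through $\rho^\vee$. So the pairing for $\rho$ has no left kernel. By symmetry it has no right kernel.

By exactness, the two modules in the statement are torsion free. They are paired into $\OO$, and non-degenerately over $E$, so they are finitely generated. The reduction $L\otimes\overline\F_\ell$ has finite length \cite[II.5.11]{Vi}. Take a Jordan--H\"older filtration of it and the dual filtration. With respect to these the reduced pairing is block triangular, and we have just seen that the diagonal blocks are non-degenerate.
\end{proof}

For irreducible $\pi$ define the Bessel distribution
\[
J_\pi(\xi)=\sum_u(\pi(\xi)u,u^\vee)^{\psi_N}.
\]
Here $u,u^\vee$ run over dual bases of the vectors fixed by a sufficiently small open subgroup.

\begin{corollary}\label{cor: test}
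Let $\pi_1,\dots,\pi_s$ be distinct absolutely irreducible generic representations over $E$ of depth $\le m$, each containing an admissible $G$-stable lattice. Then there is $\xi\in\Hk_\OO$ such that $J_{\pi_i}(\xi)=1$ for all $i$, and $\xi$ kills every irreducible representation of depth $>m$.
\end{corollary}

\begin{proof}
On $\pi_i$ write $(u,u^\vee)^{\psi_N}=l_i(u)l_i^\vee(u^\vee)$ with Whittaker functionals $l_i,l_i^\vee$. Let $\pi=\oplus\pi_i$ and $l^\vee=\sum l_i^\vee$. For $\xi\in\Hk_\OO$ define $u_\xi\in\pi$ by $(u_\xi,u^\vee)=l^\vee(\xi^\vee u^\vee)$. Then $J_{\pi_i}(\xi)=l_i(u_\xi)$.

The module $L=\{u_\xi:\xi\in\Hk_\OO\}$ is $G$-stable, and it spans $\pi$ because the $\pi_i$ are distinct. By Proposition \ref{prop: perfect}, $l^\vee$ is bounded on any admissible $G$-stable lattice. Hence $L$ is an admissible lattice. By construction $l^\vee(L^\vee)\subset\OO$. By perfectness there is $u_\xi\in L$ with $(u_\xi,\cdot)^{\psi_N}=l^\vee$, that is, $l_i(u_\xi)=1$ for all $i$.

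Finally, multiply $\xi$ by the central idempotent of depth $\le m$, which is defined over $\Z[1/p]$ \cite[Appendice A]{Dat}.
\end{proof}

\subsection{}
We also need a computation in depth zero. Let $K$ be the stabilizer of a hyperspecial vertex of the standard apartment, $K^+$ its pro-$p$ radical and $k_v$ the residue field. Assume that $\psi_N$ is trivial on $N\cap K^+$ and induces a non-degenerate character of $N(k_v)$. Let $I^-\subset K$ be the preimage of the Borel subgroup opposite to the Borel subgroup $B\supset N$. Put
\[
e=e_{K^+}e_{N\cap K,\psi_N},\qquad \mathsf w_v=|(G/B)(k_v)|/|N(k_v)|.
\]

\begin{lemma}\label{lem: Iwahori}
Let $\pi$ be an irreducible generic subquotient of an unramified principal series. Then
\[
J_\pi(e)=\vol(N\cap K),\qquad J_\pi(e_{I^-})=\mathsf w_v\vol(N\cap K^+).
\]
\end{lemma}

\begin{proof}
In the principal series the image of $e$ is a line, spanned by a section supported on $Bw_0(N\cap K)$. The same is true for $e^\vee$ in the contragredient. Computing the pairing on the big cell, we see that the matrix coefficient of these two sections vanishes on $N-(N\cap K)$.

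So exactly one irreducible subquotient is not killed by $e$, and its $K^+$-fixed vectors satisfy
\[
(u,u^\vee)^{\psi_N}=\vol(N\cap K)\,(eu,u^\vee).
\]
This subquotient is generic, hence it is $\pi$. The first formula follows.

The space $\pi^{K^+}$ is a summand of $\Ind_{B(k_v)}^{G(k_v)}1$, and it contains the Steinberg representation once. That is the only irreducible representation of $G(k_v)$ on which $ee_{I^-}$ is non-zero, and its dimension is $|N(k_v)|$. The trace of $ee_{I^-}$ on the regular representation is $\mathsf w_v$. Therefore its trace on $\pi^{K^+}$ is $\mathsf w_v/|N(k_v)|$, which gives the second formula.
\end{proof}

\section{Whittaker coefficients and parameters}\label{sec: global}

\subsection{}
We return to the global setting. Put $U=X-S$ and $\Gamma_0=\pi_1(U_{\overline\F_q})$. Let $\Gamma=\Gamma_0\rtimes\Fr^{\Z}$ be the Weil group, where $\Fr$ is a lift of the geometric Frobenius. We regard $\Gd$ as a split group over $\OO$, of relative dimension $d$. It acts on $\Gd^n$ by simultaneous conjugation, and we write $R_n=\OO[\Gd^n]^{\Gd}$. Let $\gd$ be the Lie algebra of $\Gd_E$.

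Let $\sigma$ be elliptic. The Zariski closure of its image is reductive, and $C_\sigma$ is finite. Thus, for any representation of $\Gd$, the irreducible constituents of its composite with $\sigma$ have determinants of finite order. They are therefore pure of weight $0$ \cite[VII.6]{LL}. By the Grothendieck trace formula and Poincar\'e duality,
\begin{equation}\label{eq: Lvalue}
L^S(1,\sigma,\Ad)=\frac{\det(1-\Fr^{-1}\mid H^1(\Gamma_0,\gd))}{\det(1-\Fr^{-1}\mid H^0(\Gamma_0,\gd))}.
\end{equation}
The numerator is non-zero by Deligne's bound on the weights of $H^1_c$. The denominator is non-zero since $C_\sigma$ is finite. We set
\[
D_\sigma=|C_\sigma|\,L^S(1,\sigma,\Ad)\in E^*.
\]

\subsection{}\label{sec: excursion}
Let $K^S=\prod_{v\notin S}G(\OO_v)$, let $K_S\subset G(F_S)$ be an open pro-$p$ congruence subgroup, and put
\[
M=C_c(G(F)\bs G(\A)/K^SK_S,\OO).
\]
For $h\in R_n$ and $\gamma\in\Gamma^n$ there is an excursion operator $\Theta(h,\gamma)\in\End(M)$. These were constructed on cusp forms by V.~Lafforgue \cite{VL}, and on all of $M$ by Xue \cite{X1,X2}; see also \cite[\S5]{Fe}. We use the following properties.
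\begin{enumerate}[(a)]
\item The $\Theta(h,\gamma)$ commute with each other and with the Hecke algebra, and they are compatible with change of level. The map $h\mapsto\Theta(h,\gamma)$ is an $\OO$-algebra homomorphism. If $w$ is a tuple of words then $\Theta(h\circ w,\gamma)=\Theta(h,w(\gamma))$.
\item For given $h$ and $j$, the operator $\Theta(h,\gamma)$ on $M/\lambda^j$ depends only on $\gamma$ modulo some open subgroup of $\Gamma_0$ which is normal in $\Gamma$.
\item For $v\notin S$ the operators $\Theta(h,\Fr_v)$, $h\in R_1$, are the spherical Hecke operators at $v$, and $M$ is finitely generated over the algebra which they form.
\end{enumerate}
By (a) and (c), the $\Theta(h,\gamma)$ generate a noetherian algebra. Let $\pp_\sigma$ be its ideal generated by all $\Theta(h,\gamma)-h(\sigma(\gamma))$. This may be the unit ideal. Write $M_E=M\otimes E$.

\begin{proposition}\label{prop: isolated}
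If $\sigma$ is elliptic then $M_E=M_E[\pp_\sigma]\oplus\pp_\sigma M_E$. The first summand consists of cusp forms. Every linear form on $M_E/\pp_\sigma M_E$ is integration against a cusp form.
\end{proposition}

The proof is postponed to \S\ref{sec: projector}. Let $e_\sigma$ be the projector onto the first summand. As the level varies, the first summands make up the space $\HH_\sigma$ of \cite{VL}. The linear forms make up a space $\HH_\sigma^\vee$ of cusp forms, which is dual to $\HH_\sigma$ under the bilinear Petersson pairing.

\subsection{}\label{sec: cpi}
On $G(\A)$ we take $\Delta_G^S(1)$ times the Tamagawa measure. Then $\vol(K^SK_S)\in p^{\Z}$. The Tamagawa number of $G$ is $|Z(\Gd)|$ (see \cite{BD}). On $N(F_S)$ we take the measure which, together with volume $1$ for $N(\OO_v)$, $v\notin S$, gives $N(F)\bs N(\A)$ volume $1$.

Let $\pi$ be a generic irreducible constituent of $\HH_\sigma$ which is unramified outside $S$. Let $\varphi$ run over a basis of the $K^SK_S$-fixed vectors in the $\pi$-isotypic part of $\HH_\sigma$, and let $\varphi^\vee$ be the dual basis in $\HH_\sigma^\vee$. By uniqueness of Whittaker models there is a scalar $c_\pi^{-1}$ such that
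\begin{equation}\label{eq: cpi}
\sum_\varphi\whit(\xi\varphi)\whit^\vee(\varphi^\vee)=\frac{c_\pi^{-1}\,J_{\pi_S}(\xi)}{|Z(\Gd)|\,L^S(1,\sigma,\Ad)}
\end{equation}
for all $K_S$ and all bi-$K_S$-invariant $\xi$ in the Hecke algebra of $G(F_S)$. It is $0$ if $\whit$ vanishes on the isotypic part. By the unramified computation \cite[Proposition 2.14]{LM}, it does not change when $S$ is enlarged.

Suppose that $\HH_\sigma^\vee$ is the complex conjugate of $\HH_\sigma$. This is part of the setup of \cite[\S3.2]{LM}, and it is automatic when $\sigma$ is determined by its Frobenius classes. Then $c_\pi$ is exactly the constant in \eqref{eq: LM}, for the copy of $\pi$ in $\HH_\sigma$ which is orthogonal to the forms with vanishing Whittaker function.

Now let $\xi$ be an $\OO$-valued, bi-$K_S$-invariant element of the Hecke algebra of $G(F_S)$. On $K^SK_S$-invariant functions, $\varphi^\vee\mapsto\whit^\vee(\xi^\vee\varphi^\vee)$ is a finite $\OO$-linear combination of point evaluations. It is therefore integration against an element $P_\xi\in M$, the Poincar\'e series. Similarly $\whit(M)\subset\OO$. Define
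\begin{equation}\label{eq: kappa}
\kappa(\sigma,\xi)=D_\sigma\,\whit(e_\sigma P_\xi)=\sum_\pi\frac{|\cent_\sigma|}{c_\pi}\,J_{\pi_S}(\xi).
\end{equation}
The second equality follows from \eqref{eq: cpi}.

\begin{lemma}\label{lem: enlarge}
Let $v\notin S$. There is $\xi_v\in\Hk_\OO(G(F_v))$ such that $\kappa(\sigma,\xi\otimes\xi_v)=\kappa(\sigma,\xi)$ for every elliptic $\sigma$ which is unramified outside $S$. Here the left-hand side is formed with $S\cup\{v\}$.
\end{lemma}

\begin{proof}
A conjugate $K$ of $G(\OO_v)$ by an element of the adjoint torus satisfies the hypotheses of Lemma \ref{lem: Iwahori}. Take $\xi_v=\vol(N(F_v)\cap K)^{-1}e$. Let $\pi$ contribute to the left-hand side. Then $\pi_v$ is generic of depth zero, so its supercuspidal support is compactly induced.

The Genestier--Lafforgue parametrization is compatible with $\sigma$ and with parabolic induction \cite{GL}. Hence the parameter of the supercuspidal support of $\pi_v$ is unramified and pure. By \cite[Theorem 1.2]{GHS}, if the residue field has more than $5$ elements, a pure compactly induced supercuspidal representation of an unramified group other than a torus has a ramified parameter. So $\pi_v$ is a constituent of a unitary unramified principal series. Being generic, it is the spherical constituent, by the Casselman--Shalika formula.

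Thus the same representations contribute to both sides, and $J_{\pi_v}(\xi_v)=1$ by Lemma \ref{lem: Iwahori}.
\end{proof}

\subsection{}
We will prove the following in \S\ref{sec: proof}.

\begin{theorem}\label{thm: Poincare}
Assume that $\ell\nmid p|Z(G)|$. Let $\sigma,\sigma'$ be elliptic and congruent modulo $\lambda^k$, $k\ge1$. Let $\alpha,\alpha'\in\lambda^{-k}\OO$ with $\alpha+\alpha'\in\OO$. Then for every $\OO$-valued $\xi$,
\[
\alpha\,\kappa(\sigma,\xi)+\alpha'\kappa(\sigma',\xi)\in\OO.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Local components of cuspidal representations contain admissible lattices, since $\OO$-valued cusp forms provide them. At each $v\in S$, apply Corollary \ref{cor: test} to the components of the finitely many $\pi$ which occur in $\kappa_m(\sigma)$ or $\kappa_m(\sigma')$. The product $\xi$ of the resulting test functions satisfies $\kappa(\sigma,\xi)=\kappa_m(\sigma)$ and $\kappa(\sigma',\xi)=\kappa_m(\sigma')$. For (1) take $\sigma'=\sigma$ and $(\alpha,\alpha')=(1,0)$. For (2) take $(\alpha,\alpha')=(\lambda^{-k},-\lambda^{-k})$.
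\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: algebraic}]
We may assume that $\HH_\sigma\ne0$. Let $\ell'\nmid p|Z(G)|$ and choose any isomorphism $\overline\Q_{\ell'}\simeq\C$. Let $\sigma'$ be an $\ell'$-adic parameter of a cusp form with the Satake parameters of $\sigma$.

By \cite{LL}, every irreducible representation of $\Gd$ remains irreducible under $\sigma'$, as it does under $\sigma$. The Zariski closure $H$ of the image of $\sigma'$ is reductive, so $\Gd/H$ is affine and has only constant functions. Thus $\sigma'$ has dense image. It is then determined up to conjugacy by its Frobenius classes \cite[\S6]{BHKT}.

Hence $\sum_\pi c_\pi^{-1}=\kappa_m(\sigma')\in\overline\Z_{\ell'}$. A complex number which is integral under every isomorphism with $\overline\Q_{\ell'}$ is algebraic and integral above $\ell'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: lifting}]
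Suppose that the reduction of $\sigma$ lies in the parabolic subgroup contracted by a cocharacter $\mu$. For large $n$, conjugation by $\mu(\lambda^{1/n})$ keeps $\sigma$ integral and replaces its reduction by the projection to the Levi subgroup. So, after enlarging $E$ and conjugating, we may assume that $\sigma\equiv\sigma'\pmod\lambda$. Then $\kappa_m(\sigma)\ne0$ by Theorem \ref{thm: main}, and $\whit$ does not vanish on $\HH_\sigma$.
\end{proof}

\section{Residues on spaces of parameters}\label{sec: residues}

From now on $\ell\nmid|Z(G)|=|\pi_1(\Gd)|$. Schemes in this section are affine, of finite type over $\OO$, and equipped with an action of $\Gd$. Morphisms are equivariant. Fix an invariant top form $\omega$ which generates the canonical sheaf of $\Gd$ over $\OO$.

\subsection{}
Let $\mathbb D_V$ be the equivariant dualizing complex of $V$ over $\OO$ (see \cite{Ha}). If $V$ is finite over a smooth scheme $Y$ of relative dimension $n$, then $\mathbb D_V=\RHom_{\OO[Y]}(\OO[V],\Omega^n_Y[n])$. Put
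\[
\mathbb K_V=R\Gamma(\Gd,\mathbb D_V)[-d],\qquad H_i(V)=H^{-i}(\mathbb K_V),
\]
where $R\Gamma(\Gd,\cdot)$ is rational cohomology. We use the following formal properties.
\begin{itemize}
\item A finite morphism $V\to V'$ induces a trace map $\mathbb K_V\to\mathbb K_{V'}$, which is linear over $\OO[V']^{\Gd}$.
\item The formation of $\mathbb K_V$ commutes with inverting invariant functions.
\item If $I$ is an ideal generated by invariant functions, then $\varinjlim_j\mathbb K_{V/I^j}=R\Gamma_I\mathbb K_V$. Here $V/I^j$ is the closed subscheme defined by $I^j$.
\item There is a natural map $\mathbb K_{V/\lambda^j}\to\RHom_\OO(\OO/\lambda^j,\mathbb K_V)=\mathbb K_V\otimes^L(\lambda^{-j}\OO/\OO)[-1]$. It is an isomorphism if $V$ is $\OO$-flat.
\end{itemize}
In particular, if $V$ is flat, then $\theta\in H_0(V)$ and $\beta\in\lambda^{-j}\OO$ define a class
\[
[\beta\theta]\in H_{-1}(V/\lambda^j),
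\]
which we call the polar part of $\beta\theta$.

\subsection{}\label{sec: res}
Let $Y=\Gd^{n+1}$ and $Q=\Gd^n$. Let $r:Y\to Q$ be given by $n$ words, and put $Z=r^{-1}(1)$. Let $\mathfrak a\subset R_{n+1}$ be the ideal generated by the functions
\[
y\mapsto h(y,r(y))-h(y,1),\qquad h\in R_{2n+1}.
\]
Finitely many $h$ suffice. Put $\EE=R_{n+1}/\mathfrak a$ and $A=\OO[Y]\otimes^L_{\OO[Q]}\OO$, where $\OO[Q]\to\OO$ is evaluation at $1$. The next lemma is a variant of the results of Fargues--Scholze in \cite[\S VIII.5]{FS}, and it is proved by their method.

\begin{lemma}\label{lem: FS}
We have $H^0(\Gd,A)=\EE$ and $H^i(\Gd,A)=0$ for $i>0$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be an equivariant perfect complex on $Q$. The bar complex with terms $B_j(\mathcal F)=\mathcal F\otimes\OO[Q]^{\otimes j}\otimes\OO[Y]$ resolves $\mathcal F\otimes^L_{\OO[Q]}\OO[Y]$. Let $\mathcal T(\mathcal F)$ be the cone of
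\[
\bigl|R\Gamma(\Gd,B_\bullet(\mathcal F))\bigr|\longrightarrow R\Gamma(\Gd,|B_\bullet(\mathcal F)|),
\]
where $|\cdot|$ denotes the direct sum totalization. The functor $\mathcal T$ is exact. It vanishes on $W\otimes\OO[Q]$ for any representation $W$, since in that case the augmented bar complex is equivariantly contractible. It also vanishes after $\otimes E$.

As $\ell\nmid|\pi_1(\Gd)|$, the skyscraper sheaf at $1\in\Gd_{\overline\F_\ell}$ lies in the thick subcategory of equivariant perfect complexes generated by the $W\otimes\overline\F_\ell[\Gd]$ \cite[\S VIII.5]{FS}. By external products the same holds on $Q$. Hence $\mathcal T(\OO)\otimes^L\overline\F_\ell=0$, and so $\mathcal T(\OO)=0$.

Each $B_j(\OO)$ is the coordinate ring of a power of $\Gd$. It has a good filtration, so it is acyclic \cite[II.4, II.B]{Ja}. Thus $R\Gamma(\Gd,A)$ is computed by the complex $\cdots\to R_{2n+1}\to R_{n+1}$, whose last cokernel is $\EE$.
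\end{proof}

The identity is regularly embedded in $Q$, with codimension $nd$. Hence $\omega$ gives an equivariant isomorphism $\RHom_{\OO[Y]}(A,\OO[Y])\simeq A[-nd]$. Dualizing $A\to\OO[Z]$ we obtain $\mathbb D_Z[-d]\to A$. By Lemma \ref{lem: FS} this yields compatible $R_{n+1}$-linear maps
\begin{equation}\label{eq: res}
\res:H_0(Z)\to\EE,\qquad \res:H_{-1}(Z/\lambda^j)\to\EE\otimes(\lambda^{-j}\OO/\OO).
\end{equation}

\subsection{}
Next we construct integral models of orbits. Call a tuple of elements of $\Gd$ over a field \emph{irreducible} if it lies in no proper parabolic subgroup over the algebraic closure.

\begin{lemma}\label{lem: finite}
Let $\Lambda$ be an $\OO$-algebra of finite type, and let $y\in\Gd^s(\Lambda)$ be irreducible at every point of $\Spec\Lambda$. Then the orbit map $\Gd_\Lambda\to\Gd^s_\Lambda$, $g\mapsto gyg^{-1}$, is finite.
\end{lemma}

\begin{proof}
The map is affine, so it is enough to check the valuative criterion over a complete discrete valuation ring with uniformizer $\varpi$. Suppose that $y$ and $gyg^{-1}$ are integral. Write $g=k_1\mu(\varpi)k_2$ by the Cartan decomposition. The reduction of $k_2yk_2^{-1}$ lies in the parabolic subgroup defined by $\mu$. Hence $\mu=0$ and $g$ is integral.
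\end{proof}

Fix a closed embedding $\Gd\subset\SL_{n_0}$. Fix also a finitely generated $\OO$-submodule $\Xi\subset\OO[\Gd]$ which is stable under left translation, generates the algebra, and contains the matrix coefficients of the conjugation action on $n_0\times n_0$ matrices.

Let $\Lambda$ be $\OO$-flat of finite type and $I\subset\Lambda$ an ideal. Let $y\in\Gd^s(\Lambda)$ be irreducible outside the zero set of $I$. Let $B_y\subset\Lambda[\Gd]$ be the $\Lambda$-algebra generated by the entries of the $gy_ig^{-1}$. By Lemma \ref{lem: finite}, $I^a\Xi$ is integral over $B_y$ for large $a$. For such $a$ we call
\[
V=\Spec B_y[I^a\Xi]
\]
a \emph{model} of $y$. It is $\OO$-flat and finite over $\Gd^s_\Lambda$. Outside the zero set of $I$ it equals $\Gd_\Lambda$.

If $x\in\Gd(\Lambda)$ is congruent modulo $I^a$ to a word in $y$, then $g\mapsto gxg^{-1}$ extends to a morphism $\iota_x:V\to\Gd$. By the choice of $\Xi$,
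\begin{equation}\label{eq: congr}
x\equiv x'\pmod{I^{a+j}}\quad\Longrightarrow\quad\iota_x=\iota_{x'}\text{ on }V/I^j.
\end{equation}
We use the same notation for tuples.

For $\Lambda=\OO$ we always take $I=(\lambda)$. In this case $B_y$ depends only on the closed subgroup generated by $y$, because the $\OO$-span of a group of matrices is closed. A compact $\ell$-adic Lie group is topologically finitely generated. So we may speak of a model of an elliptic parameter.

\begin{lemma}\label{lem: perturb}
Let $y\in\Gd^s(\OO)$ be irreducible over $E$, and let $V$ be a model of $y$. Then $\iota_{y'}:V\to\Gd^s$ is finite for all $y'\in\Gd^s(\OO)$ sufficiently close to $y$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem: finite} to the universal tuple over an affine neighborhood of $y$ in the irreducible locus of $\Gd^s_E$. We get monic equations for generators of $\Xi$. Their coefficients have bounded denominators as $y'$ varies in a small $\ell$-adic neighborhood of $y$. Hence there is $a'\ge a$ such that $\lambda^{a'}\Xi$ is integral over $B_{y'}$ for all these $y'$. If also $y'\equiv y\pmod{\lambda^{a'}}$, then $B_{y'}[\lambda^{a'}\Xi]=B_y[\lambda^{a'}\Xi]$, and $\OO[V]$ is finite over this ring.
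\end{proof}

Return to the setting of \S\ref{sec: res}. For $y\in Z(\OO)$, the differentials of the orbit map and of $r$ form a complex
\begin{equation}\label{eq: complex}
\gd\longrightarrow\gd^{\,n+1}\longrightarrow\gd^{\,n}.
\end{equation}
If it is acyclic, let $\tau(y)\in E^*$ be its torsion with respect to $\omega$. Thus $\tau(y)$ is the determinant of $dr_y$ on a system of vectors which completes the image of a unimodular basis of $\gd$ to a unimodular basis of $\gd^{\,n+1}$.

\begin{lemma}\label{lem: value}
Suppose that $y\in Z(\OO)$ is irreducible over $E$, with centralizer $C_y$, and that \eqref{eq: complex} is acyclic. Let $V$ be $\OO$-flat with generic fiber $\Gd_E$, and suppose that the orbit map of $y$ extends to a finite morphism $\iota_y:V\to Y$. Let $\theta\in H_0(V)$ restrict to $\lambda^b\omega$ on $\Gd_E$. Then $\iota_y$ factors through $Z$, and $f=\res(\iota_{y*}\theta)$ satisfies
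\[
(h-h(y))f=0\quad(h\in R_{n+1}),\qquad f(y)=\pm\lambda^b|C_y|\,\tau(y).
\]
The sign depends only on $n$ and $d$.
\end{lemma}

\begin{proof}
By flatness, the equations of $Z$ and the functions $h-h(y)$ vanish on $V$. This gives the factorization and, by linearity of $\res$, the first formula.

For the second formula we work over $E$. The orbit $\Omega$ of $y$ is closed. By acyclicity, $r$ is smooth along $\Omega$ and $\Omega$ is a connected component of $Z_E$. On this component $\mathbb D_Z[-d]\to A$ is division by the form $\omega^{n+1}/r^*\omega^n$. The form $\omega$ descends to $\Omega$, where it equals $\pm\tau(y)\,\omega^{n+1}/r^*\omega^n$. Its trace under the \'etale covering $\Gd_E\to\Omega$ is $|C_y|\omega$.
\end{proof}

\subsection{}
The form $\omega$ itself may have a pole on the special fiber of a model. The next result makes the polar part disappear on a larger scheme, which is controlled by a \emph{split} extension of finite groups.

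\begin{proposition}\label{prop: Hartogs}
Let $\sigma,\sigma',\alpha,\alpha'$ be as in Theorem \ref{thm: Poincare}. Then there exist
\begin{itemize}
\item models $V_\sigma,V_{\sigma'}$, classes $\theta\in H_0(V_\sigma)$ and $\theta'\in H_0(V_{\sigma'})$ with generic fiber $\lambda^b\omega$, and an integer $j\ge b+k$,
\item a finite quotient $\Delta$ of $\pi_1(U)$, acting on a finite $\ell$-group $H$,
\item a scheme $V^\flat$, killed by a power of $\lambda$, with $V_\sigma/\lambda^j$ and $V_{\sigma'}/\lambda^j$ as closed subschemes,
\item a homomorphism $x\mapsto\iota_x$ from $H\rtimes\Delta$ to the group of morphisms $V^\flat\to\Gd$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item If a tuple $x=(x_1,\dots,x_s)$ generates $H\rtimes\Delta$, then $\iota_x:V^\flat\to\Gd^s$ is finite.
\item If $x\in H\rtimes\Delta$ and $\gamma\in\pi_1(U)$ have the same image in $\Delta$, then $\iota_x=\iota_{\sigma(\gamma)}$ on $V_\sigma/\lambda^j$ and $\iota_x=\iota_{\sigma'(\gamma)}$ on $V_{\sigma'}/\lambda^j$.
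\item $[\lambda^{-b}\alpha\theta]+[\lambda^{-b}\alpha'\theta']=0$ in $H_{-1}(V^\flat)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda_0=\{(c,c')\in\OO^2:c\equiv c'\bmod\lambda^k\}$. Then $\rho=(\sigma,\sigma')$ takes values in $\Gd(\Lambda_0)$. Also, $(c,c')\mapsto\alpha c+\alpha'c'$ is an element $\boldsymbol\alpha$ of $\Hom_\OO(\Lambda_0,\OO)$, the dualizing module of $\Lambda_0$. Put $\Lambda=\Lambda_0[T]$ and $I=(\lambda,T)$.

Let $u^+(T)$ be the product, in some order, of the simple root elements of $\Gd$ with parameter $T$. Define $u^-(T)$ likewise with the negative simple roots. Choose $\delta_1,\dots,\delta_s\in\pi_1(U)$ whose images topologically generate the image of $\rho$, and set
\[
y_0=\bigl(\rho(\delta_1),\dots,\rho(\delta_s),u^+(T),u^-(T)\bigr).
\]
At a point of $\Spec\Lambda$ where $T\ne0$, the elements $u^\pm(T)$ are regular unipotent. Each lies in a unique Borel subgroup, and these two Borel subgroups are opposite. So $y_0$ is irreducible there. Where $\lambda\ne0$ it is irreducible because $\sigma,\sigma'$ are elliptic. Thus $y_0$ has a model $V=\Spec B_{y_0}[I^a\Xi]$.

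We have $V[1/\lambda]=\Gd_E\times(\A^1_E\sqcup\A^1_E)$. The closures in $V$ of the two components of $T=0$ in $V[1/\lambda]$ are models $V_\sigma,V_{\sigma'}$, with the same exponent $a$. For large $b$ the form $\lambda^b\omega$ extends to classes $\theta,\theta'$ on them.

Since $V[1/T]=\Gd\times\Spec\Lambda_0[T^{\pm1}]$, we have the class
\[
\eta=\boldsymbol\alpha\otimes\omega\wedge\frac{dT}T\in H^{-1}(\mathbb K_V[1/T]).
\]
Consider the maps of local cohomology
\[
H^{-1}(\mathbb K_V[1/T])\xrightarrow{\partial_T}H^0(R\Gamma_T\mathbb K_V)\longrightarrow H^0(R\Gamma_T\mathbb K_V[1/\lambda])\xrightarrow{\partial_\lambda}H^1(R\Gamma_I\mathbb K_V).
\]
The last two are consecutive maps in a long exact sequence, so the image of $\eta$ on the right is $0$.

On the other hand, $dT/T$ represents the fundamental class of the origin in $\A^1_E$. Hence the image of $\eta$ in the third group is, up to sign, the sum of the traces of $\alpha\omega$ and $\alpha'\omega$ from the generic fibers of $V_\sigma$ and $V_{\sigma'}$. The map $\partial_\lambda$ commutes with traces. It therefore sends this element to the sum of polar parts in (3), for any fixed $j\ge b+k$.

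As $H^1(R\Gamma_I\mathbb K_V)=\varinjlim H_{-1}(V/I^{j'})$, this sum vanishes on $V^\flat=V/I^{j'}$ for some $j'\ge j$. This is (3).

Let $\mathcal G\subset\Gd(\Lambda/I^{a+j'})$ be the finite group generated by $y_0$. Setting $T=0$ maps $\mathcal G$ onto the image $\Delta$ of $\rho$ modulo $\lambda^{a+j'}$. The kernel $H$ is an $\ell$-group, and the constants give a splitting. So $\mathcal G=H\rtimes\Delta$. By \eqref{eq: congr}, $\iota_x$ is well defined on $V^\flat$ for $x\in\mathcal G$, and (2) holds.

Finally, suppose that $x$ generates $\mathcal G$. Then $\iota_{y_0}$ is, on $V^\flat$, the composite of $\iota_x$ with a word map. The morphism $\iota_{y_0}:V^\flat\to\Gd^{s+2}$ is finite, because $\Lambda/I^{j'}$ is finite over $\OO$. Hence $\iota_x$ is finite.
\end{proof}

\section{Proof of the main theorem}\label{sec: proof}

Fix $M$ as in \S\ref{sec: excursion}, elliptic parameters $\sigma,\sigma'$, and a continuous surjection $\tilde\rho$ from $\pi_1(U)$ to a finite group. We will approximate $\Gamma$ by groups with $n+1$ generators and $n$ relations.

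\subsection{}
Let $\mathfrak u\subset R_1$ be the ideal generated by $\lambda$ and the non-leading coefficients of the characteristic polynomial of $g-1$. By property (b) there is an open subgroup $\Gamma_1\subset\Gamma_0$, normal in $\Gamma$, such that $\Theta(\mathfrak u,\delta)\subset\lambda\End(M)$ for all $\delta\in\Gamma_1$. We also require that $\tilde\rho$ and the reductions of $\sigma,\sigma'$ be trivial on $\Gamma_1$.

Let $\Gamma_2$ be the closed subgroup generated by the elements of $\Gamma_1$ of pro-order prime to $\ell$. Then $\Gamma_1/\Gamma_2$ is the maximal pro-$\ell$ quotient of $\Gamma_1$. Since $\ell\ne p$, the group $\Gamma_0/\Gamma_2$ is topologically finitely generated. The homomorphisms $\sigma,\sigma',\tilde\rho$ are trivial on $\Gamma_2$.

\begin{lemma}\label{lem: factor}
For all $h\in R_s$, the operator $\Theta(h,\gamma)$ depends only on the image of $\gamma$ in $(\Gamma/\Gamma_2)^s$.
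\end{lemma}

\begin{proof}
Let $h\in R_{s+1}$, $\gamma\in\Gamma^s$, and let $\delta\in\Gamma_1$ have pro-order prime to $\ell$. By (a) and (b) it suffices to show that, for each $j$, the function $i\mapsto\Theta(h,(\delta^i,\gamma))$ is constant modulo $\lambda^j$. By (b) it has a period prime to $\ell$. We show that it also has a period which is a power of $\ell$.

The invariants of a finitely generated equivariant module are finitely generated \cite{Se}. Apply this to the Rees algebra of $\mathfrak u\,\OO[\Gd^{s+1}]$. We find $j'$ such that the invariants in $\mathfrak u^{j'}\OO[\Gd^{s+1}]$ lie in $\mathfrak u^jR_{s+1}$. By the Cayley--Hamilton theorem, $g^{\ell^c}\equiv1\pmod{\mathfrak u^{j'}}$ for large $c$. Hence
\[
h(g^{i+\ell^c},\cdot)-h(g^i,\cdot)\in\mathfrak u^jR_{s+1}
\]
for all $i$. At $(\delta,\gamma)$, the homomorphism $\Theta$ maps this ideal into $\lambda^j\End(M)$.
\end{proof}

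\subsection{}
Choose $\gamma_1,\dots,\gamma_n\in\Gamma_0$ which topologically generate $\Gamma_0/\Gamma_2$. Let $\mathfrak F$ be the free profinite group on $x_1,\dots,x_n$, and let $\pr:\mathfrak F\to\Gamma_0$ send $x_i$ to $\gamma_i$.

The curve $U$ is affine, so $\Gamma_0$ has cohomological dimension $\le1$ and is projective. Hence there is a homomorphism $\mathsf s:\Gamma_0\to\mathfrak F$ such that $\pr\circ\,\mathsf s$ is the identity modulo $\Gamma_2$. Define an endomorphism of $\mathfrak F$ by
\[
\Phi(x)=\mathsf s(\Fr\,\pr(x)\Fr^{-1}).
\]
Put $\gamma=(\gamma_1,\dots,\gamma_n,\Fr)$. The $n$ profinite words
\[
r_\infty(x,t)=\bigl(tx_it^{-1}\Phi(x_i)^{-1}\bigr)_{i}
\]
satisfy $r_\infty(\gamma)\in\Gamma_2^n$. In particular, $y=\sigma(\gamma)$ satisfies $r_\infty(y)=1$. Profinite words can be evaluated on $\Gd(\OO[\epsilon]/\epsilon^2)$, so the complex \eqref{eq: complex} is defined for $r_\infty$ at $y$.

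\begin{lemma}\label{lem: torsion}
This complex is acyclic, and its torsion is $\pm L^S(1,\sigma,\Ad)$. The sign depends only on $n$ and $d$.
\end{lemma}

\begin{proof}
The complex $\gd\to Z^1(\mathfrak F,\gd)=\gd^{\,n}$ computes $H^*(\mathfrak F,\gd)$. Let $\Psi$ be its endomorphism which is $\Ad\sigma(\Fr)^{-1}$ in degree $0$ and $c\mapsto\Ad\sigma(\Fr)^{-1}(c\circ\Phi)$ in degree $1$. Differentiating $r_\infty$ identifies \eqref{eq: complex} with the shifted cone of $1-\Psi$, up to signs and factors $\Ad\sigma(\Fr)$, which have determinant $1$.

On $H^0(\mathfrak F,\gd)=H^0(\Gamma_0,\gd)$ the map $\Psi$ is $\Fr^{-1}$. On $H^1(\mathfrak F,\gd)$ it is $\pr^*\circ\Fr^{-1}\circ\,\mathsf s^*$. Continuous cocycles on $\Gamma_0$ factor through $\Gamma_0/\Gamma_2$, so $\mathsf s^*\pr^*$ is the identity on $H^1(\Gamma_0,\gd)$. Therefore
\[
\det(1-\Psi\mid H^i(\mathfrak F,\gd))=\det(1-\Fr^{-1}\mid H^i(\Gamma_0,\gd)),\qquad i=0,1.
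\]
Both determinants are non-zero, so the cone is acyclic. Its torsion is their quotient, which is \eqref{eq: Lvalue}.
\end{proof}

Replace each $\Phi(x_i)$ by a sequence of ordinary words converging to it. This gives word maps $r_\nu:Y\to Q$, $\nu=1,2,\dots$. Let $Z_\nu$, $\mathfrak a_\nu$, $\EE_\nu$ be attached to $r_\nu$ as in \S\ref{sec: res}. By Lemma \ref{lem: factor} and property (b), for each $j$ we have
\begin{equation}\label{eq: relations}
\Theta(\mathfrak a_\nu,\gamma)\subset\lambda^j\End(M)\quad\text{and}\quad r_\nu(\tilde\rho(\gamma))=1\qquad\text{for }\nu\gg0.
\end{equation}

\begin{lemma}\label{lem: Hensel}
For large $\nu$ there are $y_\nu\in Z_\nu(\OO)$ such that $y_\nu\to y$, $C_{y_\nu}=C_\sigma$, the complex \eqref{eq: complex} for $r_\nu$ at $y_\nu$ is acyclic, and $\tau(y_\nu)\to\pm L^S(1,\sigma,\Ad)$.
\end{lemma}

\begin{proof}
Let $G'$ be the centralizer of $C_\sigma$ in $\Gd_E$. Then $y\in G'(E)^{n+1}$, and $r_\nu$ maps $G'^{\,n+1}$ to $G'^{\,n}$. Take $C_\sigma$-invariants in Lemma \ref{lem: torsion}. It follows that the differentials of these restrictions at $y$ converge to a surjective map. Also $r_\nu(y)\to1$.

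The $r_\nu$ are defined over $\OO$, so in fixed analytic charts of $G'$ their power series are uniformly bounded. Hensel's lemma now gives zeros $y_\nu\in G'(E)^{n+1}$ which tend to $y$. Thus $C_{y_\nu}\supset C_\sigma$.

The orbit of $y$ is closed. By Luna's slice theorem, $C_{y_\nu}$ is conjugate to a subgroup of $C_\sigma$ for large $\nu$. So the two groups are equal. The last two assertions follow from Lemma \ref{lem: torsion} by continuity.
\end{proof}

\subsection{}\label{sec: projector}
Let $V_\sigma$ be any model of $\sigma$, and let $\theta\in H_0(V_\sigma)$ have generic fiber $\lambda^b\omega$. By Lemma \ref{lem: perturb}, $\iota_{y_\nu}:V_\sigma\to Z_\nu$ is finite for large $\nu$. Let $f_\nu\in R_{n+1}$ be a lift of $\res(\iota_{y_\nu*}\theta)\in\EE_\nu$, and put $\Theta_\nu=\Theta(f_\nu,\gamma)$. By Lemmas \ref{lem: value} and \ref{lem: Hensel},
\begin{equation}\label{eq: limitvalue}
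f_\nu(y)\longrightarrow\varepsilon\lambda^bD_\sigma\ne0,
\end{equation}
where the sign $\varepsilon$ depends only on $n$ and $d$. Moreover, for each $j$,
\begin{equation}\label{eq: killed}
\pp_\sigma\Theta_\nu M\subset\lambda^jM\qquad\text{for }\nu\gg0.
\end{equation}
Indeed, for the generators $\Theta(h,\gamma)-h(y)$ this follows from Lemma \ref{lem: value} and \eqref{eq: relations}. Any other generator of $\pp_\sigma$ is congruent modulo $\lambda^j$ to one of these. This is by (a), (b) and Lemma \ref{lem: factor}, since $\gamma$ generates a dense subgroup of $\Gamma/\Gamma_2$.

\begin{proof}[Proof of Proposition \ref{prop: isolated}]
Let $t_1,\dots,t_s$ generate $\pp_\sigma$. The cokernel of $(t_i):M\to M^s$ is a noetherian module, so its $\lambda$-power torsion is killed by some $\lambda^c$. Hence \eqref{eq: killed} gives
\begin{equation}\label{eq: near}
\Theta_\nu M\subset M[\pp_\sigma]+\lambda^{j-c}M\qquad\text{for }\nu\gg0.
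\end{equation}
Both $M[\pp_\sigma]$ and $M/\pp_\sigma M$ are finite over $\OO$, and $\Theta_\nu$ acts on them by the scalar $f_\nu(y)$.

Let $x\in M[\pp_\sigma]\cap\pp_\sigma M$. Then $f_\nu(y)x\to0$ by \eqref{eq: killed}, so $x=0$ by \eqref{eq: limitvalue}. Let $l:M\to\OO$ kill both $\pp_\sigma M$ and $M[\pp_\sigma]$. Then $f_\nu(y)l=l\circ\Theta_\nu\to0$ by \eqref{eq: near}, so $l=0$. This proves the decomposition.

The elements of $M_E[\pp_\sigma]$ are compactly supported and Hecke-finite, so they are cuspidal \cite[Proposition 8.23]{VL}.

A linear form on $M_E/\pp_\sigma M_E$ is integration against an automorphic Hecke eigenform. Suppose that this form is not cuspidal. Consider its constant term along a parabolic subgroup which is minimal among those where the constant term is non-zero. We see that the Satake parameters of $\sigma$ come from a cuspidal representation of a proper Levi subgroup $L$. By \cite{VL} they come from a parameter $\Gamma\to\widehat L$. By Chebotarev's theorem, $\Ad\circ\,\sigma$ then has a trivial constituent, coming from the center of $\widehat L$. This contradicts ellipticity.
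\end{proof}

Together, \eqref{eq: limitvalue} and \eqref{eq: near} show that $\Theta_\nu P\to\varepsilon\lambda^bD_\sigma e_\sigma P$ in the $\lambda$-adic topology, for every $P\in M$. In particular, by \eqref{eq: kappa},
\begin{equation}\label{eq: limit}
\whit(\Theta_\nu P_\xi)\longrightarrow\varepsilon\lambda^b\kappa(\sigma,\xi).
\end{equation}

\subsection{}
\begin{proof}[Proof of Theorem \ref{thm: Poincare}]
Take the data of Proposition \ref{prop: Hartogs}. By Shafarevich's theorem, every finite split embedding problem with nilpotent kernel over a global field has a surjective solution \cite[Theorem 9.6.7]{NSW}. So the projection of the Galois group of $F$ onto $\Delta$ lifts to a continuous surjection $\tilde\rho$ onto $H\rtimes\Delta$.

By Lemma \ref{lem: enlarge} we may enlarge $S$ until $\tilde\rho$ is unramified outside $S$, without changing $\kappa(\sigma,\xi)$ or $\kappa(\sigma',\xi)$. Choose $K_S$ such that $\xi$ is bi-$K_S$-invariant. Carry out the constructions of this section for $M,\sigma,\sigma',\tilde\rho$, with the same words $r_\nu$ for both parameters. Primes denote the objects attached to $\sigma'$.

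Let $j_1\ge j$ be such that $\lambda^{j_1}$ kills $V^\flat$, and let $\nu$ be large. By \eqref{eq: relations} we have a homomorphism
\[
\mathcal K:H_{-1}(Z_\nu/\lambda^{j_1})\xrightarrow{\res}\EE_\nu\otimes(\lambda^{-j_1}\OO/\OO)\longrightarrow E/\OO,
\]
where the second map sends $f\otimes\beta$ to $\beta\,\whit(\Theta(f,\gamma)P_\xi)$.

The tuple $\tilde\rho(\gamma)$ generates $H\rtimes\Delta$ and satisfies the relations $r_\nu$. By Proposition \ref{prop: Hartogs}(1) it defines a finite morphism
\[
\iota_{\tilde\rho(\gamma)}:V^\flat\longrightarrow Z_\nu/\lambda^{j_1}.
\]
By Proposition \ref{prop: Hartogs}(2) and \eqref{eq: congr}, this morphism agrees with $\iota_{y_\nu}$ on $V_\sigma/\lambda^j$, and with $\iota_{y'_\nu}$ on $V_{\sigma'}/\lambda^j$.

Push the relation of Proposition \ref{prop: Hartogs}(3) forward along $\iota_{\tilde\rho(\gamma)}$ and apply $\mathcal K$. By the compatibility of the two maps in \eqref{eq: res}, we get
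\[
\lambda^{-b}\alpha\,\whit(\Theta_\nu P_\xi)+\lambda^{-b}\alpha'\,\whit(\Theta'_\nu P_\xi)\in\OO.
\]
Now let $\nu\to\infty$ and use \eqref{eq: limit} for $\sigma$ and $\sigma'$. The sign $\varepsilon$ is the same for both, so the theorem follows.
\end{proof}

\section{An example}\label{sec: example}

Let $G$, $F$ and $\ell$ be as in Theorem \ref{thm: Kl}. Both $G$ and $\Gd$ have trivial center. Let $d_1,\dots,d_\varrho$ be the degrees of $G$, where $\varrho$ is the rank. We define $\psi_N$ by means of a pinning, a non-trivial character of $\F_q$ and the differential $dt/t$. It is unramified outside $S_0=\{0,\infty\}$. At these two places it satisfies the hypothesis of Lemma \ref{lem: Iwahori} with $K=G(\OO_v)$.

\subsection{}
Let $I_0^-$ be the opposite Iwahori subgroup at $0$, and $I_\infty^+$ the pro-$p$ Iwahori subgroup at $\infty$ which contains $N(\OO_\infty)$. Let $\chi$ be an affine generic character of $I_\infty^+$ which agrees with $\psi_N$ on $N(\OO_\infty)$. Its compact induction is an irreducible representation $\pi_\infty$, the simple supercuspidal representation \cite{GrR}.

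We recall the following from \cite[Lemma 2.1 and Theorems 1--4]{HNY}. The functions on $G(F)\bs G(\A)/K^{S_0}I_0^-$ which transform by $\chi$ under $I_\infty^+$ form a line. It is spanned by a cusp form $\varphi_0$ which is supported on the trivial double coset, with $\varphi_0(1)=1$. The Hecke eigenvalues of $\varphi_0$ are those of a local system $\sigma_0$ with Zariski dense image, which is therefore its parameter. The monodromy of $\sigma_0$ at $0$ is regular unipotent. The sheaf $\Ad\circ\,\sigma_0$ has no inertia invariants at $\infty$, and its middle extension has no cohomology.

Let $\pi_0$ be the representation generated by $\varphi_0$. Put $\xi_0=e_{I_0^-}\otimes e_{I_\infty^+,\chi}$ and
\[
\mathsf w=\frac{|(G/B)(\F_q)|}{|N(\F_q)|}=\prod_{i=1}^\varrho\frac{1-q^{-d_i}}{1-q^{-1}}.
\]

\begin{lemma}\label{lem: Kl}
For every generic $\pi$ with $\pi(\xi_0)\ne0$ we have $J_{\pi_{S_0}}(\xi_0)=\mathsf w$. Moreover, $c_{\pi_0}=1=|\cent_{\sigma_0}|$.
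\end{lemma}

\begin{proof}
Let $N_1=N(\A)\cap K^{S_0}I_0^-I_\infty^+$. The line bundle of degree $-1$ on $\mathbb P^1$ has no cohomology, so $N_1\to N(F)\bs N(\A)$ is bijective. Thus $\vol(N_1)=1$ and $\whit(\varphi_0)=1$.

The matrix coefficient of the $\chi$-eigenvector in $\pi_\infty$ is $\chi$ extended by zero. Hence $J_{\pi_\infty}(e_{I_\infty^+,\chi})=\vol N(\OO_\infty)$. Together with Lemma \ref{lem: Iwahori} at $0$ and $\vol(N_1)=1$, this gives the first assertion.

The group $G(F)\cap K^{S_0}I_0^-I_\infty^+$ is trivial. For the measure of \S\ref{sec: cpi} we therefore have
\[
(\varphi_0,\overline{\varphi_0})=q^{d}\cdot q^{-d}|B(\F_q)|\cdot q^{-d}|N(\F_q)|=(1-q^{-1})^\varrho.
\]
By the facts recalled above, $H^1_c(\mathbb G_{m,\overline\F_q},\Ad\circ\,\sigma_0)$ is the space of inertia invariants at $0$, that is, the centralizer of a regular nilpotent element. Frobenius acts on it with eigenvalues $q^{1-d_i}$. Hence $L^{S_0}(1,\sigma_0,\Ad)=\prod_i(1-q^{-d_i})$.

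Now \eqref{eq: cpi} with $\xi=\xi_0$ reads
\[
(1-q^{-1})^{-\varrho}=c_{\pi_0}^{-1}\,\mathsf w\prod_i(1-q^{-d_i})^{-1},
\]
so $c_{\pi_0}=1$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{thm: Kl}]
Since $\ell\nmid|G(\F_q)|$, the measure $\mathsf w^{-1}\xi_0$ is $\OO$-valued. For $v\in S-S_0$, choose $\xi_v$ by Corollary \ref{cor: test} with $m=0$, applied to the components at $v$ of $\pi_0$ and of the representations $\pi$ in the statement. Let $\xi$ be the product of $\mathsf w^{-1}\xi_0$ and the $\xi_v$. By Lemma \ref{lem: Kl}, the sum in the theorem is $\kappa(\sigma,\xi)$.

A generic constituent of $\HH_{\sigma_0}$ which has depth zero at $v\notin S_0$ is unramified at $v$, by the proof of Lemma \ref{lem: enlarge}. So only $\pi_0$ contributes to $\kappa(\sigma_0,\xi)$, and $\kappa(\sigma_0,\xi)=1$ by Lemma \ref{lem: Kl}.

Theorem \ref{thm: Poincare} now gives $\kappa(\sigma,\xi)\equiv1\pmod{\lambda^k}$. In particular the sum is non-zero, so $\whit$ does not vanish on $\HH_\sigma$.
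\end{proof}

\end{document}
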